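\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\setenumerate{label=(\alph*)}
\allowdisplaybreaks[1]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\VMO}{VMO}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\calclayout

\begin{document}

\title[Lyapunov submanifolds and Riesz transforms]
{Characterizations of Lyapunov submanifolds of arbitrary codimension in terms of Riesz transforms}
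\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma\subset\R^n$ be a compact Ahlfors regular set of integer dimension $d$, where $1\le d\le n-1$, and let $\omega$ be a Zygmund modulus of continuity. We prove that $\Sigma$ is a $\CC^{1,\omega}$-submanifold without boundary if and only if the Riesz transforms $R_j1$ belong to $\CC^\omega(\Sigma)$ and every nonempty, relatively open and closed part of $\Sigma$ links a cycle. The last condition holds for all topological manifolds, and for boundaries of Ahlfors regular domains, where the result was known. Under the same condition, $R_j1\in\VMO$ implies that $\Sigma$ is Reifenberg flat with vanishing constant. The Clifford algebra identity used for domains is replaced by a Liouville theorem proved by Morse theory: the superlevel sets of a Riesz potential are $(n-d-1)$-connected unless its measure is close to a plane at arbitrarily large scales.
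\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of main result}\label{sec:intro}

The purpose of this paper is to recognize Lyapunov submanifolds of $\R^n$, of any codimension, from the action of the Riesz transforms on the constant function. Throughout, $d$ and $n$ are integers with $1\le d\le n-1$, and
\[
k:=n-d.
\]
A compact set $\Sigma\subset\R^n$ is a $\CC^{1,\omega}$-\emph{submanifold} if near each of its points it coincides, after a rigid motion, with the graph of a $\CC^1$ map from an open subset of $\R^d$ into $\R^k$ whose derivative belongs to $\CC^\omega$. In particular, it has no boundary. Here $\CC^\omega$ is the space of bounded functions with $|f(x)-f(y)|\le C\omega(|x-y|)$.

Suppose only that $\Sigma$ is compact and Ahlfors regular of dimension $d$, and let $\sigma:=\HH^d\lfloor\Sigma$. The distributional Riesz transforms of $1$ act on Lipschitz functions $\phi$ by
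\begin{equation}\label{eq:R1}
\langle R_j1,\phi\rangle:=\frac12\int_\Sigma\int_\Sigma\frac{x_j-y_j}{|x-y|^{d+1}}\big(\phi(x)-\phi(y)\big)\,d\sigma(y)\,d\sigma(x),\qquad 1\le j\le n.
\end{equation}
We say that $R_j1$ belongs to a function space if \eqref{eq:R1} is given by integration against a member of that space.

In codimension one it is customary to assume that $\Sigma$ bounds a domain. The counterpart in codimension $k$ is that $\Sigma$ links a $(k-1)$-cycle. We call a closed set $E\subset\R^n$ \emph{linked} if
\begin{equation}\label{eq:linked}
\widetilde H_{k-1}(\R^n\setminus E)\neq0,
\end{equation}
where $\widetilde H$ is reduced singular homology with integer coefficients. We call $E$ \emph{fully linked} if all its nonempty, relatively open and closed subsets are linked. The two notions agree for connected sets. Compact topological $d$-manifolds and compact boundaries of Ahlfors regular domains are fully linked (Example~\ref{ex:linked}). No rectifiability, orientability or local topological regularity is implied.

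Here is our main result. The remaining terminology is explained in Sections~\ref{sec:gmt} and~\ref{sec:pot}.

\begin{theorem}\label{thm:main}
Let $\Sigma\subset\R^n$ be a compact Ahlfors regular set of dimension $d$, and set $\sigma:=\HH^d\lfloor\Sigma$ and $D:=\diam\Sigma$. Let $\omega:(0,D)\to(0,\infty)$ be bounded and non-decreasing, with $\omega(0^+)=0$, and assume that
\begin{equation}\label{eq:zyg}
\sup_{0<t<D}\frac1{\omega(t)}\Big(\int_0^t\omega(s)\frac{ds}s+t\int_t^D\omega(s)\frac{ds}{s^2}\Big)<\infty.
\end{equation}
Then the following statements are equivalent.
\begin{enumerate}
\item $\Sigma$ is a $\CC^{1,\omega}$-submanifold.
\item $\Sigma$ is fully linked, and $R_j1\in\CC^\omega(\Sigma)$ for each $j\in\{1,\dots,n\}$.
\item $\Sigma$ is fully linked, and for every odd function $Q\in\CC^2(\R^n\setminus\{0\})$ which is positive homogeneous of degree $-d$, the limit
\begin{equation}\label{eq:T}
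Tf(x):=\lim_{\eps\to0^+}\int_{\Sigma\setminus\overline{B(x,\eps)}}Q(x-y)f(y)\,d\sigma(y),\qquad f\in\CC^\omega(\Sigma),
\end{equation}
exists uniformly on $\Sigma$ and defines a bounded operator on $\CC^\omega(\Sigma)$.
\end{enumerate}
\end{theorem}

When $\Sigma$ is the boundary of an Ahlfors regular domain, this characterization is due to D.~Mitrea, M.~Mitrea and J.~Verdera \cite{MMV} for $\omega(t)=t^\alpha$, and to J.J.~Mar\'in, J.M.~Martell, D.~Mitrea and M.~Mitrea \cite{MMMM} for general $\omega$. Both proofs recover the unit normal from the formula
\begin{equation}\label{eq:clifford}
\nu=-4\,\mathbf C\Big(\sum_j(R_j1)e_j\Big),
\end{equation}
where $\mathbf C$ is the Cauchy--Clifford operator and the $R_j$ are suitably normalized. This formula comes from the jump relations across $\Sigma$. When $k\ge2$ the set $\Sigma$ has no sides, the Riesz kernel is not harmonic, and no substitute for \eqref{eq:clifford} is known.

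At the other end of the scale lies the David--Semmes problem, which asks whether $R_j1\in{\rm BMO}$ for all $j$ forces uniform rectifiability. It was solved by F.~Nazarov, X.~Tolsa and A.~Volberg \cite{NTV} in codimension one, and the remaining higher codimensions are treated in the recent preprint \cite{OAI}. Uniform rectifiability gives flatness at most locations and scales, and it allows singularities. Theorem~\ref{thm:main} has to exclude singularities altogether.

The implication (b)$\Rightarrow$(a) does not depend on $\sigma$ being Hausdorff measure, and it has an endpoint version. For a finite Ahlfors regular measure $\mu$, let $R\mu$ be the vector defined by \eqref{eq:R1} with $\mu$ in place of $\sigma$.

\begin{theorem}\label{thm:vmo}
Let $\mu$ be an Ahlfors regular measure of dimension $d$ whose support $\Sigma$ is compact and fully linked.
\begin{enumerate}[label={\rm(\roman*)}]
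\item If $R\mu\in\VMO(\Sigma,\mu)$, then $\Sigma$ is a topological $d$-manifold and is Reifenberg flat with vanishing constant.
\item If $R\mu\in\CC^\omega(\Sigma)$ with $\omega$ as in Theorem~\ref{thm:main}, then $\Sigma$ is a $\CC^{1,\omega}$-submanifold.
\end{enumerate}
\end{theorem}

For Ahlfors regular domains, the condition $R_j1\in\VMO$ is characterized in \cite[Theorem~1.5]{MMV}. We do not claim a converse to (i).

Blow-ups of the measures in Theorem~\ref{thm:vmo} are \emph{reflectionless}, meaning that their Riesz transform is weakly constant on their support. B.~Jaye and F.~Nazarov \cite[Question~1.2(b)]{JN2} asked whether every Ahlfors regular reflectionless measure is \emph{flat}, that is, a constant multiple of $\HH^d$ on a $d$-plane. They proved this in the plane \cite{JN0}. X.~Tolsa \cite[Question~4.10]{Tol} lists the question as open for all $d\ge2$. L.~Chen, H.~Liu and H.~Liu \cite{CLL} answer it for Lipschitz graphs of finite $\dot H^{1/2}$ energy whose density differs from a constant by an $L^2$ function, and for measures which are flat outside a compact set. Blow-ups come with no such information at infinity, so we need the following result.

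\begin{theorem}\label{thm:rigid}
Let $\mu$ be a reflectionless Ahlfors regular measure of dimension $d$ with unbounded support $E$. If $E$ is linked, then $\mu$ is flat. In particular, $\mu$ is flat if $E$ is a topological $d$-manifold outside a closed set of $\HH^{d-1}$-measure zero.
\end{theorem}

We do not prove that a reflectionless measure must have linked support, so the question of Jaye and Nazarov is not settled here in full. For the same reason, we leave open whether the linking condition in Theorem~\ref{thm:main}(b) is redundant.

The source of rigidity is a statement about arbitrary Ahlfors regular measures. In it, $u$ is a renormalized Riesz potential of $\mu$, whose gradient is the Riesz transform of $\mu$, and $\beta$ is the $L^2$ flatness number \eqref{eq:beta}.

\begin{theorem}\label{thm:morse}
Let $\mu$ be an Ahlfors regular measure of dimension $d$ with unbounded support $E$, and let $u$ be the trace of a potential of $\mu$. Suppose that $\liminf_{r\to\infty}\beta(x_0,r)>0$ for some $x_0\in E$. Then for every $t\in\R$ and every $j\in\{0,\dots,k-1\}$, each continuous map from $S^j$ into $\{x\in\R^n:u(x)>t\}$ is null-homotopic in that set.
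\end{theorem}

For $k=1$ this says that a disconnected superlevel set forces flatness along a sequence of large scales. Conclusions of that kind are usually drawn from the Alt--Caffarelli--Friedman formula \cite{ACF}, which is specific to codimension one. Our proof starts from the fact, recorded by F.R.~Harvey and H.B.~Lawson \cite[Section~10]{HL}, that the Hessian of a Riesz potential has nonnegative trace on $(d+1)$-planes. Turning such a condition into a bound on Morse indices is a classical idea \cite{AF,Wu}. The difficulty is that $u$ may grow linearly, so critical points escape to infinity, and the obvious penalizations have Hessians as large as that of $u$. We add one variable and use a barrier which restores compactness at an arbitrarily small cost in the Hessian.

The passage from flatness at one scale to flatness at smaller scales, in Lemma~\ref{lem:improve}, follows the scheme of \cite{OAI}: one normalizes the heights above a plane, bounds their fractional energy, and shows that the limit is affine. We include a proof because we need a rate governed by $\omega$. No result of \cite{OAI} is used.

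The paper is organized as follows. Section~\ref{sec:gmt} collects facts about growth functions and Ahlfors regular measures, and Section~\ref{sec:top} contains the topology. Potentials and reflectionless measures are introduced in Section~\ref{sec:pot}, and the local regularity theory is in Section~\ref{sec:improve}. Theorems~\ref{thm:morse} and~\ref{thm:rigid} are proved in Sections~\ref{sec:morse} and~\ref{sec:rigid}. Section~\ref{sec:sio} deals with singular integrals on Lyapunov submanifolds, and Section~\ref{sec:main} completes the proofs of Theorems~\ref{thm:vmo} and~\ref{thm:main}.

\section{Growth functions and geometric measure theory}\label{sec:gmt}

\begin{definition}
A non-decreasing function $\omega:(0,\infty)\to[0,\infty)$ with $\omega(0^+)=0$ is \emph{admissible} if there are $M\ge1$ and $\alpha\in(0,1)$ such that
\begin{equation}\label{eq:adm}
\omega(\lambda t)\le M\lambda^\alpha\omega(t)\quad\text{for all }t>0,\ \lambda\ge1.
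\end{equation}
The zero function is allowed.
\end{definition}

A function $\omega$ as in Theorem~\ref{thm:main} will be extended by the constant $\omega(D^-)$ to $[D,\infty)$. By \cite[Lemma~2.7(b)]{MMMM}, there is $C\ge2$ such that
\begin{equation}\label{eq:tail}
\frac{\omega(t)}t\le W(t):=\int_t^\infty\omega(s)\frac{ds}{s^2}\le C\,\frac{\omega(t)}t\quad\text{for all }t>0.
\end{equation}
Hence $W'(t)\le-W(t)/(Ct)$ almost everywhere, and $W(\lambda t)\le\lambda^{-1/C}W(t)$ for $\lambda\ge1$. Therefore $\omega$ is admissible, with $M=C$ and $\alpha=1-1/C$. In particular, $t^\alpha\le C'\omega(t)$ for $0<t\le D$.

\begin{definition}
A Borel measure $\mu$ on $\R^n$, whose support $E$ has more than one point, is $A$-\emph{regular} if $\mu(B(x,r))\le Ar^d$ for all $x\in\R^n$ and $r>0$, and $\mu(B(x,r))\ge A^{-1}r^d$ for all $x\in E$ and $0<r<\diam E$. It is \emph{Ahlfors regular} if it is $A$-regular for some $A$. A closed set $\Sigma$ is Ahlfors regular if $\HH^d\lfloor\Sigma$ is Ahlfors regular with support $\Sigma$.
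\end{definition}

From now on $\mu$ is $A$-regular with support $E$. Unless indicated otherwise, constants depend only on $n$ and $A$. The measures $\mu$ and $\HH^d\lfloor E$ are comparable. We identify $\R^n$ with $\R^n\times\{0\}\subset\R^{n+1}$. A dyadic decomposition gives, for $X\in\R^{n+1}$ and $r>0$,
\begin{equation}\label{eq:growth}
\int_{|X-y|<r}\frac{d\mu(y)}{|X-y|^{d-1}}\le Cr,\qquad\int_{|X-y|\ge r}\frac{d\mu(y)}{|X-y|^{d+1}}\le\frac Cr.
\end{equation}

For $x\in E$ and $r>0$, the \emph{rescaling} $\mu_{x,r}(F):=r^{-d}\mu(x+rF)$ is again $A$-regular. We write $\mu_j\to\mu$ if the $\mu_j$ are $A$-regular, their supports $E_j$ contain $0$, $\diam E_j\to\infty$, and $\mu_j$ converges weakly to $\mu$. Every sequence with the first three properties has such a subsequence. The limit is $A$-regular with unbounded support $E$, and $E_j\to E$ locally in the Hausdorff sense. A limit of $\mu_{x,r_j}$ with $r_j\to0$ is a \emph{tangent measure} at $x$.

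For $x\in E$, $r>0$ and an affine $d$-plane $L$, set
\begin{equation}\label{eq:beta}
\beta(x,r,L):=\Big(\frac1{r^{d+2}}\int_{B(x,r)}\dist(y,L)^2\,d\mu(y)\Big)^{1/2},\qquad\beta(x,r):=\inf_L\beta(x,r,L),
\end{equation}
and
\[
b(x,r):=\inf_{L\ni x}\frac1r\max\Big\{\sup_{y\in E\cap B(x,r)}\dist(y,L),\ \sup_{y\in L\cap B(x,r)}\dist(y,E)\Big\}.
\]
A compact set $E$ is \emph{Reifenberg flat with vanishing constant} if $\sup_{x\in E}b(x,r)\to0$ as $r\to0$. If $\mu_j\to\mu$ and $E_j\ni x_j\to x$, then
\begin{equation}\label{eq:usc}
\limsup_{j\to\infty}\beta_{\mu_j}(x_j,r)\le2^{(d+2)/2}\beta_\mu(x,2r).
\end{equation}

Let $\pi_L$ denote the nearest point projection onto $L$. The next fact is standard; cf.\ \cite{DS}.

\begin{lemma}\label{lem:planes}
Let $x\in E$ and $0<r\le\diam E$. If $\beta(x,r,L)\le\eta$ and $\beta(x,r,L')\le\eta$, then $|\pi_L-\pi_{L'}|\le C\eta r$ on $B(x,r)$.
\end{lemma}

\begin{proof}
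By Chebyshev's inequality, two thirds of the mass of $B(x,r)$ lies within $C\eta r$ of both planes. This gives the claim unless $\eta$ is small. By the upper bound on $\mu$, there is $\lambda>0$ such that the $\lambda r$-neighborhood of any affine subspace of dimension less than $d$ carries at most a third of that mass. So we can choose $d+1$ points of $B(x,r)$ within $C\eta r$ of both planes, each at distance at least $\lambda r$ from the affine span of its predecessors. The claim follows for small $\eta$.
\end{proof}

We shall use Reifenberg's topological disk theorem \cite{Rei} in the form stated in \cite[Theorem~1.1]{DT}.

\begin{theorem}\label{thm:reif}
There is $\eps_{\rm R}=\eps_{\rm R}(n)>0$ with the following property. Let $E$ be closed, $x\in E$ and $\rho>0$, and assume that $b(y,r)\le\eps_{\rm R}$ for all $y\in E\cap B(x,10\rho)$ and $0<r\le10\rho$. Then there are a $d$-plane $P\ni x$ and a homeomorphism $g$ of $\R^n$ such that
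\begin{equation}\label{eq:reif}
|g(z)-z|\le\rho/100\ \text{ for all }z\in\R^n,\qquad E\cap B(x,\rho)=g(P)\cap B(x,\rho).
\end{equation}
\end{theorem}

\section{Linked sets and meridians}\label{sec:top}

\begin{lemma}\label{lem:small}
Let $m\ge0$ be an integer. If $F\subset\R^n$ is closed and $\HH^m(F)=0$, then $\widetilde H_j(\R^n\setminus F)=0$ for $j\le n-m-1$.
\end{lemma}

\begin{proof}
Represent a class by a piecewise linear cycle $Z$, and let $Z$ bound a piecewise linear $(j+1)$-chain in $\R^n$ with carrier $G$. Since $m+j+1\le n$, we have $\HH^n(F\times G)=0$, so $F-G$ is a Lebesgue null set. Thus $G+w$ misses $F$ for some arbitrarily small $w$. The cycle $Z$ is homologous to $Z+w$ in $\R^n\setminus F$, and $Z+w$ bounds there.
\end{proof}

Let $S\subset E$ be closed sets such that $\Gamma:=E\setminus S$ is a nonempty topological $d$-manifold. Alexander duality \cite[Theorem~6.9.10]{Spa} and the exact sequence of a pair give an exact sequence
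\begin{equation}\label{eq:exact}
H_k(\R^n\setminus S)\to H^d_c(\Gamma)\to\widetilde H_{k-1}(\R^n\setminus E)\to\widetilde H_{k-1}(\R^n\setminus S),
\end{equation}
in which $H^d_c(\Gamma)\cong H_k(\R^n\setminus S,\R^n\setminus E)$. The group $H^d_c(\Gamma)$ is a direct sum of nonzero cyclic groups, one for each component of $\Gamma$. Each is generated by the class of any coordinate ball in that component.

For $x\in\Gamma$, the \emph{meridian} $\mathfrak m_E(x)\in\widetilde H_{k-1}(\R^n\setminus E)$ is the image of the class of a coordinate ball about $x$. It is defined up to sign and depends only on the component of $x$. Suppose that a homeomorphism of a neighborhood of $x$ carries $E$ to a $d$-plane. Since duality is natural with respect to inclusions of open sets, $\mathfrak m_E(x)$ is then represented by the preimage of a small sphere normal to that plane. Combining \eqref{eq:exact} with Lemma~\ref{lem:small} gives the following.

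\begin{lemma}\label{lem:merid}
If $\HH^d(S)=0$, then the meridians generate $\widetilde H_{k-1}(\R^n\setminus E)$. If $\HH^{d-1}(S)=0$, then all meridians are nonzero, and $E$ is linked.
\end{lemma}

\begin{example}\label{ex:linked}
Taking $S=\varnothing$, we see that a compact topological $d$-manifold is fully linked.

Next, let $k=1$ and let $\Sigma$ be the compact boundary of an Ahlfors regular domain $\Omega$. Then $\Sigma$ is also the boundary of $\R^n\setminus\overline\Omega$; see \cite[Section~4]{MMMM}. Write $\Sigma=\Sigma'\cup\Sigma''$ with $\Sigma',\Sigma''$ compact and disjoint, and $\Sigma'\ne\varnothing$. A small ball centered on $\Sigma'$ misses $\Sigma''$ and contains points $p\in\Omega$ and $q\notin\overline\Omega$. The class of $p-q$ is nonzero in $\widetilde H_0(\R^n\setminus\Sigma)$ and zero in $\widetilde H_0(\R^n\setminus\Sigma'')$. By the Mayer--Vietoris sequence it is nonzero in $\widetilde H_0(\R^n\setminus\Sigma')$. So $\Sigma$ is fully linked.
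\end{example}

\section{Riesz potentials and reflectionless measures}\label{sec:pot}

Write points of the open half-space $\R^{n+1}_+$ as $X=(x,h)$ with $h>0$. For $z\in\R^n$ and $h\ge0$, let $p_h(z):=(|z|^2+h^2)^{-(d+1)/2}$. A \emph{potential} of $\mu$ is a function $U\in\CC^\infty(\R^{n+1}_+)$ such that, for some $a\in\R^n$,
\begin{equation}\label{eq:U}
\begin{aligned}
\nabla_xU(x,h)&=a+\int\big[(x-y)p_h(x-y)+y\,p_1(y)\big]\,d\mu(y),\\
\partial_hU(x,h)&=\int h\,p_h(x-y)\,d\mu(y).
\end{aligned}
\end{equation}
The integrals converge by \eqref{eq:growth} and define a curl-free field. So potentials exist, and they are unique up to affine functions of $x$. Differentiating, we find
\begin{equation}\label{eq:hess}
\nabla^2U(X)=\int\Big(I-(d+1)\frac{(X-y)\otimes(X-y)}{|X-y|^2}\Big)\frac{d\mu(y)}{|X-y|^{d+1}}.
\end{equation}
With $\ell(X):=\dist(X,E)\ge h$, it follows from \eqref{eq:growth} that
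\begin{equation}\label{eq:Ubounds}
0<\partial_hU(X)\le\frac{Ch}{\ell(X)}\le C,\qquad|\nabla^2U(X)|\le\frac C{\ell(X)}.
\end{equation}
In particular, $U$ extends continuously to $h=0$. We call $u:=U(\cdot,0)$ its \emph{trace}.

Let $\phi$ be Lipschitz with compact support, and let $0<h'<h$. By antisymmetry,
\begin{multline*}
\int\big[\nabla_xU(x,h')-\nabla_xU(x,h)\big]\phi(x)\,d\mu(x)\\
=\frac12\iint(x-y)(p_{h'}-p_h)(x-y)\big(\phi(x)-\phi(y)\big)\,d\mu(y)\,d\mu(x).
\end{multline*}
Moreover,
\begin{equation}\label{eq:ph}
0\le p_{h'}(z)-p_h(z)\le p_0(z)-p_h(z)\le C\min\{1,h^2|z|^{-2}\}\,p_0(z).
\end{equation}
Hence $\langle R\mu,\phi\rangle:=\lim_{h\to0}\int\nabla_xU(\cdot,h)\,\phi\,d\mu$ exists, and
\begin{equation}\label{eq:rate}
\Big|\langle R\mu,\phi\rangle-\int\nabla_xU(\cdot,h)\,\phi\,d\mu\Big|\le Ch\,\Lip(\phi)\,\mu(\supp\phi).
\end{equation}
We call $\phi$ \emph{balanced} if $\int\phi\,d\mu=0$. For balanced $\phi$ the pairing does not depend on $U$. Up to sign it is the pairing of Jaye and Nazarov \cite{JN1}, and for finite $\mu$ it agrees with \eqref{eq:R1}.

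\begin{definition}
Let $\omega:(0,\infty)\to[0,\infty)$ be non-decreasing. The measure $\mu$ \emph{has modulus} $\omega$ if
\begin{equation}\label{eq:modulus}
|\langle R\mu,\phi\rangle|\le\omega(r)\,r^{d/2}\|\phi\|_{L^2(\mu)}
\end{equation}
whenever $x\in E$, $r>0$, and $\phi$ is balanced and supported in $B(x,r)$. It is \emph{reflectionless} if it has modulus $0$.
\end{definition}

If $\mu$ has modulus $\omega$, then $\mu_{x,r}$ has modulus $\omega(r\,\cdot)$.

\begin{lemma}\label{lem:limit}
Let $\mu_j\to\mu$, where $\mu_j$ has modulus $\omega_j$ and $\omega_j\to0$ pointwise. Then $\mu$ is reflectionless.
\end{lemma}

\begin{proof}
Let $\phi$ be balanced for $\mu$. Fix a compactly supported Lipschitz function $\eta$ with $\int\eta\,d\mu>0$. There are $c_j\to0$ such that $\phi_j:=\phi-c_j\eta$ is balanced for $\mu_j$. Take $a=0$ in \eqref{eq:U}. By weak convergence and \eqref{eq:growth}, $\nabla U_j\to\nabla U$ locally uniformly in $\R^{n+1}_+$. Since \eqref{eq:rate} is uniform in $j$, we get $\langle R\mu,\phi\rangle=\lim_j\langle R\mu_j,\phi_j\rangle=0$.
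\end{proof}

If $\mu$ is reflectionless, then $\langle R\mu,\phi\rangle$ is a fixed vector times $\int\phi\,d\mu$. So there is exactly one choice of $a$ for which $\langle R\mu,\phi\rangle=0$ for all $\phi$. We call the corresponding potentials \emph{normalized}. The gradient bound below is a version of the Cotlar-type estimate in \cite{JN1}.

\begin{lemma}\label{lem:normal}
Let $\mu$ be reflectionless with unbounded support, and let $U$ be a normalized potential.
\begin{enumerate}
\item $|\nabla U|\le C$ in $\R^{n+1}_+$.
\item If $x\in E$, $r_j\to0$ and $\mu_{x,r_j}\to\nu$, then $r_j^{-1}[U((x,0)+r_j\,\cdot)-u(x)]$ converges, locally uniformly up to $h=0$, to the normalized potential of $\nu$ which vanishes at the origin.
\item If $\mu=\theta\HH^d\lfloor L$ is flat, then $U(X)=c_d\,\theta\dist(X,L)+{\rm const}$, with $c_d>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in E$, apply \eqref{eq:rate} to $\phi=(1-|\cdot-x|/h)_+$. Using \eqref{eq:Ubounds} and the lower bound on $\mu$, we get $|\nabla U(x,h)|\le C$. Given any $X=(x,h)$, move vertically to $(x,h+\ell(X))$ and then horizontally to a point above $E$. This can be done along a path of length at most $2\ell(X)$ which stays at distance at least $\ell(X)$ from $E$. So (a) follows from \eqref{eq:Ubounds}.

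The functions in (b) are normalized potentials of $\mu_{x,r_j}$, and they are uniformly Lipschitz. Any subsequential limit is a potential of $\nu$, and it is normalized by \eqref{eq:rate}. This determines the limit.

In (c), integrating symmetrically over $L$ shows that the stated function is a potential, with $c_d=\int_{\R^d}p_1$. Its horizontal gradient vanishes above $L$, so it is normalized.
\end{proof}

The next lemma uses the touching ball argument familiar from \cite{Vih,NTV}.

\begin{lemma}\label{lem:flat}
Let $\mu$ be reflectionless with unbounded support $E$.
\begin{enumerate}
\item If $E$ is contained in a $d$-plane, then $\mu$ is flat.
\item $\inf\{\beta(x,r):x\in E,\ r>0\}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $E$ is a proper subset of an affine subspace $V$ of dimension $m$. Some open ball in $V\setminus E$ has a point of $E$ on its boundary. Let $\nu$ be a tangent measure at that point. It is reflectionless by Lemma~\ref{lem:limit}. It is supported in $\{y\in V_0:y\cdot\xi\ge0\}$, where $V_0$ is the direction of $V$ and $\xi\in V_0$ is a unit vector. For its normalized potential and $0<h<H$,
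\[
\int(y\cdot\xi)\,[p_h(y)-p_H(y)]\,d\nu(y)=\xi\cdot[\nabla_xU(0,H)-\nabla_xU(0,h)]\le C.
\]
By monotone convergence, $\int(y\cdot\xi)\,|y|^{-d-1}d\nu(y)<\infty$. Therefore, for every $s>0$,
\[
\int_{B(0,s)}y\cdot\xi\,d\nu_{0,r}(y)\le s^{d+1}\int_{B(0,rs)}\frac{y\cdot\xi}{|y|^{d+1}}\,d\nu(y)\longrightarrow0\quad\text{as }r\to0.
\]
So tangent measures of $\nu$ at $0$ are supported in a subspace of dimension $m-1$.

The support of an $A$-regular measure cannot lie in a subspace of dimension less than $d$, and it cannot fill a subspace of dimension greater than $d$. Starting with $V=\R^n$ and iterating, we reach a measure supported in a $d$-plane. By a diagonal argument it is a limit of rescalings of $\mu$, and \eqref{eq:usc} gives (b).

If $E$ lies in a $d$-plane $V$, the same argument shows that $E=V$. Then $\mu=\theta\HH^d\lfloor V$, with $\theta$ bounded above and away from zero. The classical Riesz transforms $\mathcal R_i\theta\in{\rm BMO}(V)$ satisfy $\int(\mathcal R_i\theta)\phi\,d\mu=0$ for all balanced $\phi$, so they are constant. Since $\sum_i\mathcal R_i^2=-I$ on ${\rm BMO}$, the function $\theta$ is constant.
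\end{proof}

\section{Improvement of flatness}\label{sec:improve}

Fix $\alpha\in(0,1)$ and set $\alpha':=(1+\alpha)/2$. For $x\in E$ and $r>0$, define the \emph{excess}
\[
\mathcal E(x,r):=\inf_L\sup_{s\ge r}\,(r/s)^{\alpha'}\beta(x,s,L).
\]

\begin{lemma}\label{lem:improve}
There exist $\tau,\delta\in(0,1/2)$, depending only on $n$, $A$ and $\alpha$, with the following property. Let $\mu$ have modulus $\omega$, and let $x\in E$, $0<r\le\delta\diam E$ and $0<\eps\le\delta$. If $\mathcal E(x,r)\le\eps$ and $\omega(r/\delta)\le\delta\eps$, then
\[
\mathcal E(x,\tau r)\le\tau^\alpha\eps\quad\text{and}\quad b(x,s)\le\eps_{\rm R}\ \text{ for }\ \tau r\le s\le r.
\]
\end{lemma}

\begin{proof}
The value of $\tau$ is specified at the end. Suppose that the statement fails for $\delta=1/j$ for all large $j$, with measures $\mu_j$, moduli $\omega_j$ and numbers $\eps_j\le1/j$. After rescaling, $x=0$ and $r=1$. Choose planes $L_j$ such that $\beta_{\mu_j}(0,s,L_j)\le2\eps_js^{\alpha'}$ for all $s\ge1$.

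Write $y=(y',y'')\in\R^d\times\R^k$ and $P:=\R^d\times\{0\}$. After a rotation, $L_j=\{y''=a_j\}$, and $a_j\to0$. Along a subsequence, $\mu_j\to\mu$. By Lemmas~\ref{lem:limit} and~\ref{lem:flat}, $\mu=\theta\HH^d\lfloor P$ with $\theta$ constant. Since $E_j\to P$ locally, the conclusion about $b$ holds for large $j$. So it is the conclusion about $\mathcal E$ that fails.

Set $f_j(y):=(y''-a_j)/\eps_j$. Then
\begin{equation}\label{eq:fj}
\int_{B(0,s)}|f_j|^2\,d\mu_j\le4s^{d+2+2\alpha'}\quad\text{for }s\ge1.
\end{equation}
Along a further subsequence, $f_j\mu_j$ converges weakly to $f\mu$, where $f$ satisfies \eqref{eq:fj} with respect to $\mu$. Since $\alpha'<1$, we also have
\begin{equation}\label{eq:fjtail}
\int_{|y|\ge s}\frac{|f_j(y)|}{|y|^{d+2}}\,d\mu_j(y)\le Cs^{\alpha'-1}\quad\text{for }s\ge1,
\end{equation}
with $C$ depending also on $\alpha$.

\smallskip\noindent\emph{Step 1: an energy estimate.}
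Fix $N\ge1$ and put $B:=B(0,4N)$. Let $\phi$ be balanced for $\mu_j$ and supported in $B(0,2N)$. Denote by $\Lambda_{j,h}(\phi)$ the last $k$ components of $\eps_j^{-1}\int\nabla_xU_j(\cdot,h)\phi\,d\mu_j$, and by $\Lambda_{j,0}(\phi)$ their limit as $h\to0$. By Fubini's theorem and antisymmetry, for $h\ge0$,
\begin{equation}\label{eq:split}
\begin{aligned}
\Lambda_{j,h}(\phi)&=\frac12\iint_{B\times B}\big(f_j(x)-f_j(y)\big)\big(\phi(x)-\phi(y)\big)p_h(x-y)\,d\mu_j(x)\,d\mu_j(y)\\
&\quad+\int_{\R^n\setminus B}\Big(\int\big(f_j(x)-f_j(y)\big)p_h(x-y)\phi(x)\,d\mu_j(x)\Big)d\mu_j(y).
\end{aligned}
\end{equation}
As $\phi$ is balanced, the inner integral in the second line is at most
\[
C_N\|\phi\|_{L^2(\mu_j)}\big(|y|^{-d-1}+|f_j(y)|\,|y|^{-d-2}\big).
\]
So the second line is at most $C_N\|\phi\|_{L^2(\mu_j)}$. By hypothesis, for $j\ge2N$,
\begin{equation}\label{eq:smallL}
|\Lambda_{j,0}(\phi)|\le j^{-1}(2N)^{d/2}\|\phi\|_{L^2(\mu_j)}.
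\end{equation}

Let $\eta$ be a Lipschitz cutoff which equals $1$ on $B(0,N)$ and is supported in $B(0,2N)$. Let $g$ be a component of $f_j$ minus its mean with respect to $\eta^2\mu_j$. Then $\|g\|_{L^2(B,\mu_j)}\le C_N$, and $\phi:=\eta^2g$ is balanced. We have
\[
\big(g(x)-g(y)\big)\big(\phi(x)-\phi(y)\big)=\big((\eta g)(x)-(\eta g)(y)\big)^2-g(x)g(y)\big(\eta(x)-\eta(y)\big)^2.
\]
By \eqref{eq:growth} and the Cauchy--Schwarz inequality, the last term contributes at most $C_N$ to \eqref{eq:split}. Hence
\begin{equation}\label{eq:energy}
\iint_{B(0,N)\times B(0,N)}\frac{|f_j(x)-f_j(y)|^2}{|x-y|^{d+1}}\,d\mu_j(x)\,d\mu_j(y)\le C_N\quad\text{for }j\ge2N.
\end{equation}

\smallskip\noindent\emph{Step 2: the limit is affine.}
Let $\phi\in\CC^\infty_c(\R^n)$ be balanced for $\mu$, and define $\phi_j$ as in the proof of Lemma~\ref{lem:limit}. We compare \eqref{eq:split} at heights $h\le1$ and $0$, using \eqref{eq:ph}. The first lines differ by $O(h^{1/2})$, by the Cauchy--Schwarz inequality, \eqref{eq:energy} and \eqref{eq:growth}. The second lines differ by $O(h^2)$. Together with \eqref{eq:smallL}, this gives
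\[
\limsup_{j\to\infty}|\Lambda_{j,h}(\phi_j)|\le C_\phi h^{1/2}.
\]
On the other hand, for $h>0$,
\[
\Lambda_{j,h}(\phi_j)=\int f_j(x)\Big(\int p_h(x-y)\big(\phi_j(x)-\phi_j(y)\big)\,d\mu_j(y)\Big)d\mu_j(x).
\]
The inner integral converges locally uniformly as $j\to\infty$, and it is $O((1+|x|)^{-d-2})$ uniformly in $j$. By \eqref{eq:fjtail}, we may pass to the limit in $j$.

On $P$, the limiting inner integral converges as $h\to0$ to a positive multiple of $(-\Delta)^{1/2}\phi$. It is $O((1+|x|)^{-d-2})$ uniformly in $h\le1$. Therefore
\begin{equation}\label{eq:frac}
\int_Pf\,(-\Delta)^{1/2}\phi\,d\HH^d=0
\end{equation}
for all $\phi\in\CC_c^\infty(P)$ with integral zero.

On Schwartz functions with integral zero, $\sup_x(1+|x|)^{d+2}|(-\Delta)^{1/2}\phi(x)|$ is bounded by a Schwartz seminorm. So \eqref{eq:frac} extends to these functions by density. It follows that the Fourier transform of $f$ is supported at the origin, and $f$ is a polynomial. By \eqref{eq:fj}, it is affine. Its coefficients are bounded in terms of $n$ and $A$, because $\int_{B(0,1)}|f|^2d\mu\le4$.

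\smallskip\noindent\emph{Step 3: conclusion.}
For $0<\rho<1$ and $x\in E_j$, let $f_j^\rho(x)$ be the mean of $f_j$ with respect to the measure $(1-|\cdot-x|/\rho)_+\,\mu_j$. By \eqref{eq:energy},
\[
\int_{B(0,1)}|f_j-f_j^\rho|^2\,d\mu_j\le C\rho.
\]
By weak convergence, $\limsup_j\sup_{x\in E_j\cap B(0,1)}|f_j^\rho(x)-f(x')|\le C\rho$. As $\rho$ is arbitrary,
\[
\int_{B(0,1)}|f_j(x)-f(x')|^2\,d\mu_j(x)\longrightarrow0.
\]

Let $L_j':=\{y''=a_j+\eps_jf(y')\}$, so that $\dist(y,L_j')\le\eps_j|f_j(y)-f(y')|$. Then $\beta_{\mu_j}(0,s,L_j')=o(\eps_j)$ uniformly for $\tau\le s\le1$. For $s\ge1$, \eqref{eq:fj} gives $\beta_{\mu_j}(0,s,L_j')\le C_0\eps_js^{\alpha'}$, where $C_0$ depends only on $n$ and $A$. Hence $\mathcal E_{\mu_j}(0,\tau)\le C_0\tau^{\alpha'}\eps_j$ for large $j$. This is a contradiction if $\tau$ was chosen with $C_0\tau^{\alpha'}\le\tau^\alpha$.
\end{proof}

\begin{proposition}\label{prop:reg}
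Let $\mu$ have an admissible modulus $\omega$. There are $\eps_*,\kappa\in(0,1)$ and $C$, depending only on $n,A,M,\alpha$, with the following property. Let $x\in E$ and $0<r_0\le\diam E$, assume that $\beta(x,r_0)\le\eps_*$ and $\omega(r_0)\le\eps_*$, and set $\rho:=\kappa r_0$. Then:
\begin{enumerate}[label={\rm(\roman*)}]
\item $\beta(y,r)\le C\varpi(r)$ for $y\in E\cap B(x,\rho)$ and $0<r\le\rho$, where $\varpi(r):=(r/r_0)^\alpha+\omega(r)$.
\item There are a $d$-plane $P\ni x$ and a homeomorphism $g$ satisfying \eqref{eq:reif}.
\item If also $\int_0^t\omega(s)\,ds/s\le C'\omega(t)$ for small $t$, then $E$ coincides near $x$ with a $\CC^1$ graph whose derivative belongs to $\CC^\varpi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $r_1:=\kappa_1r_0$ with $\kappa_1\le\delta$, and let $y\in E\cap B(x,r_0/2)$. Choose $L$ with $\beta(x,r_0,L)\le2\eps_*$. Then $\beta(y,s,L)\le2\kappa_1^{-(d+2)/2}\eps_*$ for $r_1\le s\le r_0/2$, and $\beta(y,s,L)\le C$ for $s\ge r_0/2$. Choosing first $\kappa_1$ and then $\eps_*\le\delta^2$ small, we obtain $\mathcal E(y,r_1)\le\delta$. For $i\ge0$, define
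\[
\eps_i:=\max\Big\{\tau^{i\alpha}\delta,\ \max_{0\le l\le i}\tau^{(i-l)\alpha}\delta^{-1}\omega(\tau^lr_1/\delta)\Big\}.
\]
Then $\tau^\alpha\eps_i\le\eps_{i+1}\le\delta$ and $\omega(\tau^ir_1/\delta)\le\delta\eps_i$. By induction, Lemma~\ref{lem:improve} gives $\mathcal E(y,\tau^ir_1)\le\eps_i$ for all $i$, and $b(y,r)\le\eps_{\rm R}$ for all $r\le r_1$. By \eqref{eq:adm}, $\eps_i\le C\varpi(\tau^ir_1)$. Taking $\kappa:=\kappa_1/10$, we obtain (i), and (ii) follows from Theorem~\ref{thm:reif}.

For (iii), let $y\in E$ be close to $x$, let $r$ be small, and choose $L_{y,r}$ with $\beta(y,r,L_{y,r})\le C\varpi(r)$. Apply Lemma~\ref{lem:planes} at the scales $2^{-i}r$, and use $\sum_i\varpi(2^{-i}r)\le C\varpi(r)$. This yields a plane $L_y\ni y$, independent of $r$, with $|\pi_{L_{y,r}}-\pi_{L_y}|\le C\varpi(r)r$ on $B(y,r)$. If $z\in E$ and $|y-z|=r$, comparing $L_{z,r}$ with $L_{y,2r}$ on $B(z,r)$ gives
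\begin{equation}\label{eq:tangent}
\dist(z,L_y)\le C\varpi(r)\,r,\qquad\angle(L_y,L_z)\le C\varpi(r).
\end{equation}
So a neighborhood of $x$ in $E$ is a Lipschitz graph over a subset of $L_x$. That subset is open, by (ii) and invariance of domain. By \eqref{eq:tangent}, the graph is differentiable, its tangent planes are the $L_y$, and its derivative belongs to $\CC^\varpi$.
\end{proof}

For $\mu$ with an admissible modulus, let
\[
E_\reg:=\{x\in E:\lim_{r\to0}\beta(x,r)=0\},\qquad S:=E\setminus E_\reg.
\]
By Proposition~\ref{prop:reg}, $E_\reg$ is relatively open in $E$ and is a topological $d$-manifold. If $\mu$ is reflectionless, $E_\reg$ is a $\CC^1$ submanifold.

\begin{lemma}\label{lem:ae}
If $\mu$ has an admissible modulus, then $\HH^d(S)=0$.
\end{lemma}

\begin{proof}
Otherwise $S$ has a point $x$ of $\mu$-density one. Let $\mu_{x,r_j}\to\nu$ with $r_j\to0$. By Lemmas~\ref{lem:limit} and~\ref{lem:flat}(b), there are $z\in\supp\nu$ and $s>0$ with $2^{(d+2)/2}\beta_\nu(z,2s)<\eps_*$. By \eqref{eq:usc}, for large $j$ there are $x_j\in E$ with $|x_j-x|\le(|z|+1)r_j$ and $\beta(x_j,sr_j)\le\eps_*$. Proposition~\ref{prop:reg} shows that $B(x_j,\kappa sr_j)$ misses $S$. This ball has measure at least $A^{-1}(\kappa sr_j)^d$, which contradicts the choice of $x$.
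\end{proof}

\begin{lemma}\label{lem:sphere}
In the situation of Proposition~\ref{prop:reg}, all points of $E\cap B(x,\rho/2)$ lie in the same component of $E_\reg$ as $x$. Moreover, the sphere
\[
Z:=\{x+w:w\perp P,\ |w|=\rho/2\}
\]
satisfies $\dist(Z,E)\ge\rho/4$ and represents $\pm\mathfrak m_E(x)$.
\end{lemma}

\begin{proof}
The set $g(P\cap B(x,2\rho/3))$ is connected, is contained in $E\cap B(x,\rho)\subset E_\reg$, and contains $E\cap B(x,\rho/2)$. This proves the first claim. The set $E\cap B(x,\rho)$ lies within $\rho/100$ of $P$, which gives the distance bound. So $Z$ and $g(Z)$ are homotopic in $\R^n\setminus E$. Finally, $g(Z)$ represents the meridian at $g(x)$, and $g(x)\in E\cap B(x,\rho/2)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:morse}}\label{sec:morse}

After a translation and a dilation, we may assume that $x_0=0$ and
\begin{equation}\label{eq:nonflat}
\beta(0,r)\ge\beta_0>0\quad\text{for all }r\ge1.
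\end{equation}
Let $\mathbf e:=(0,1)\in\R^n\times\R$ and $\langle X\rangle:=(1+|X|^2)^{1/2}$. For a linear subspace $V\subset\R^{n+1}$, let $\Pi_V$ be the orthogonal projection onto $V$, and let $\tr_V$ denote the trace of a quadratic form restricted to $V$. If $\dim V=d+1$, then \eqref{eq:hess} gives
\begin{equation}\label{eq:psh}
\tr_V\nabla^2U(X)=(d+1)\int\frac{\dist(y,X+V)^2}{|X-y|^{d+3}}\,d\mu(y).
\end{equation}
We first make the positivity of \eqref{eq:psh} quantitative.

\begin{lemma}\label{lem:strict}
Under \eqref{eq:nonflat}, there is $c_1=c_1(n,A,\beta_0)>0$ such that
\[
\tr_V\nabla^2U(X)\ge c_1\,\frac{h\,\partial_hU(X)}{\langle X\rangle^2}
\]
for all $X=(x,h)\in\R^{n+1}_+$ and all subspaces $V$ of dimension $d+1$.
\end{lemma}

\begin{proof}
Write $\ell:=\ell(X)$, $r:=\langle X\rangle$ and $q:=|\Pi_V\mathbf e|$. Then $\ell\le r$, because $0\in E$. By \eqref{eq:Ubounds}, it suffices to prove that $\tr_V\nabla^2U(X)\ge c\,h^2/(\ell r^2)$.

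Suppose first that $q\le h/(4\ell)$. Let $x_*\in E$ satisfy $|X-x_*|=\ell$. For $y\in\R^n$ with $|y-x_*|<\ell$, we have $|X-y|\le2\ell$ and
\[
\dist(y,X+V)\ge(X-y)\cdot(\mathbf e-\Pi_V\mathbf e)\ge h-2\ell q\ge h/2.
\]
Since $\mu(B(x_*,\ell))\ge A^{-1}\ell^d$, the right-hand side of \eqref{eq:psh} is at least $c\,h^2/\ell^3\ge c\,h^2/(\ell r^2)$.

Suppose now that $q>h/(4\ell)$. Then $L:=(X+V)\cap\R^n$ is a $d$-plane. Given $y\in\R^n$, let $Y$ be its projection onto $X+V$. The last coordinate of $Y$ has absolute value at most $|y-Y|$. So we reach $L$ from $Y$ by moving a distance at most $|y-Y|/q$ parallel to $\Pi_V\mathbf e$. Thus $\dist(y,L)\le(2/q)\dist(y,X+V)$. We restrict the integral in \eqref{eq:psh} to $B(0,r)$, where $|X-y|\le2r$, and obtain
\[
\tr_V\nabla^2U(X)\ge c\,\frac{q^2\beta(0,r)^2}{r}\ge c\,\beta_0^2\,\frac{h^2}{\ell^2r}\ge c\,\beta_0^2\,\frac{h^2}{\ell r^2}.\qedhere
\]
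\end{proof}

The barrier is
\[
\psi(X):=h^{1-\gamma}\langle X\rangle^{2\gamma},\qquad0<\gamma\le1/2.
\]

\begin{lemma}\label{lem:barrier}
For all $X\in\R^{n+1}_+$ and all subspaces $V$ of dimension $d+1$,
\begin{equation}\label{eq:barrier}
\partial_h\psi\ge\frac\psi{2h}\ge\frac12\max\big\{h^{-\gamma},\langle X\rangle^\gamma\big\},\qquad\tr_V\nabla^2\psi\le2\gamma(d+3)\frac{\psi}{\langle X\rangle^2}.
\end{equation}
\end{lemma}

\begin{proof}
We compute
\[
\nabla\log\psi=(1-\gamma)\frac{\mathbf e}h+2\gamma\frac X{\langle X\rangle^2},\qquad\nabla^2\log\psi\le-(1-\gamma)\frac{\mathbf e\otimes\mathbf e}{h^2}+2\gamma\frac I{\langle X\rangle^2}.
\]
The first claim follows, since $\langle X\rangle\ge\max\{1,h\}$. With $\lambda_1:=|\Pi_V\mathbf e|/h$ and $\lambda_2:=1/\langle X\rangle$,
\begin{align*}
\psi^{-1}\tr_V\nabla^2\psi&\le\big((1-\gamma)\lambda_1+2\gamma\lambda_2\big)^2-(1-\gamma)\lambda_1^2+2\gamma(d+1)\lambda_2^2\\
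&=\gamma(1-\gamma)(4\lambda_1\lambda_2-\lambda_1^2)+\big(4\gamma^2+2\gamma(d+1)\big)\lambda_2^2.
\end{align*}
Since $4\lambda_1\lambda_2-\lambda_1^2\le4\lambda_2^2$, this is at most $2\gamma(d+3)\lambda_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:morse}]
Fix $\gamma\in(0,1/2]$ with $4\gamma(d+3)<c_1$. Let $\varphi:S^j\to\{u>t\}$ be continuous, where $j\le k-1$. As the target is open, we may assume that $\varphi$ is Lipschitz.

\smallskip\noindent\emph{Step 1: a disk in the half-space.}
For $h\ge|x|$, the lower bound on $\mu(B(0,h))$ gives $\partial_hU(x,h)\ge c>0$. So there is $H$ such that $U(\cdot,H)>t$ on the convex hull of $\varphi(S^j)$. Lift $\varphi$ vertically to height $H$, and cone it off at that height. Since $\partial_hU>0$, this extends $\varphi$ to a Lipschitz map $\Phi$ from the closed unit ball of $\R^{j+1}$ into $\{U>t\}\subset\overline{\R^{n+1}_+}$. Choose $\eps>0$ so small that
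\[
F:=U-t-\eps\psi
\]
is positive on the image of $\Phi$. Note that $F(\cdot,0)=u-t$.

\smallskip\noindent\emph{Step 2: critical points.}
By \eqref{eq:Ubounds} and \eqref{eq:barrier}, there is a compact set $\mathcal K\subset\R^{n+1}_+$ outside which $\partial_hF\le-1$. At a critical point of $F$ we have $\eps\partial_h\psi=\partial_hU$, and hence $\eps\psi\le2h\,\partial_hU$. Lemmas~\ref{lem:strict} and~\ref{lem:barrier} then give
\[
\tr_V\nabla^2F\ge\big(c_1-4\gamma(d+3)\big)\frac{h\,\partial_hU}{\langle X\rangle^2}>0
\]
for every $V$ of dimension $d+1$. So at each critical point, $\nabla^2F$ has at most $d$ nonpositive eigenvalues.

Take $\chi\in\CC_c^\infty(\R^{n+1}_+)$ with $0\le\chi\le1$ and $\chi=1$ near $\mathcal K$. For $v\in\R^{n+1}$, set $G(X):=F(X)-\chi(X)\,v\cdot X$. If $|v|$ is small, then $G>0$ on the image of $\Phi$, and $\partial_hG<0$ outside $\mathcal K$. The critical points of $G$ are then the solutions of $\nabla F=v$ in $\mathcal K$. By compactness they are close to critical points of $F$, so their Hessians have at most $d$ nonpositive eigenvalues. By Sard's theorem, we may choose $v$ so that they are all nondegenerate. There are then finitely many of them.

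\smallskip\noindent\emph{Step 3: the flow.}
The vector field $\mathcal Y:=\chi\nabla G-(1-\chi)\mathbf e$ is smooth on $\R^{n+1}$ and equals $-\mathbf e$ outside $\supp\chi$. In $\R^{n+1}_+$ it satisfies $\mathcal Y\cdot\nabla G>0$, except at the critical points of $G$. Fix $h_0>0$ with $\supp\chi\subset\{h\ge h_0\}$.

A forward trajectory which enters $\{0\le h<h_0\}$ reaches $\R^n$ in finite time. Any other forward trajectory in $\R^{n+1}_+$ stays in a compact subset of $\R^{n+1}_+$, and therefore converges to a critical point of $G$. Near these points $\mathcal Y=\nabla G$, so the dimension of each stable manifold is the number of negative eigenvalues of $\nabla^2G$, which is at most $d$.

Let $\mathcal S\subset\{h\ge h_0\}$ be the union of the stable manifolds. For $X\in\overline{\R^{n+1}_+}\setminus\mathcal S$, let $\pi(X)\in\R^n$ be the point where the trajectory of $X$ meets $\R^n$. By transversality, $\pi$ is continuous. It is the identity on $\R^n$, and $G(\pi(X))\ge G(X)$.

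\smallskip\noindent\emph{Step 4: general position.}
The set $\mathcal S$ is a countable union of smooth submanifolds of dimension at most $d$, and $d+(j+1)\le n$. So for almost every $w\in\R^{n+1}$, the image of $\Phi+w$ misses $\mathcal S$. Let $\zeta:[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,h_0/4]$ and equal to $1$ on $[h_0/2,\infty)$. For such a $w$, sufficiently small, the map
\[
\widetilde\Phi:=\Phi+\zeta(\Phi\cdot\mathbf e)\,w
\]
extends $\varphi$ and takes values in $\{G>0\}\setminus\mathcal S$. Then $\pi\circ\widetilde\Phi$ extends $\varphi$ and takes values in $\{x\in\R^n:G(x,0)>0\}=\{u>t\}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:rigid}}\label{sec:rigid}

Let $\mu$ be reflectionless with unbounded support $E$, and let $u$ be the trace of a normalized potential. By Lemma~\ref{lem:normal}(a), $u$ is Lipschitz.

\begin{lemma}\label{lem:levels}
The following statements are true.
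\begin{enumerate}
\item If $x\in E_\reg$, then $u>u(x)$ on every sufficiently small sphere about $x$ in the normal space to $E_\reg$ at $x$.
\item $\HH^{d-1}(E\cap\{u=t\})=0$ for almost every $t\in\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in E_\reg$, and let $L$ be the tangent space there, viewed as a linear subspace. Every tangent measure at $x$ is reflectionless and supported in $L$. By Lemma~\ref{lem:flat}(a), it is flat. By Lemma~\ref{lem:normal}, every sequence $r_j\to0$ has a subsequence along which
\[
\frac{u(x+r_jz)-u(x)}{r_j}\longrightarrow c\,\dist(z,L)
\]
locally uniformly in $z$, for some $c>0$. This proves (a). It also shows that $u(y)-u(x)=o(|y-x|)$ as $y\to x$ in $E$.

Consequently $u$ is constant on each component of the $\CC^1$ manifold $E_\reg$, and $u(E_\reg)$ is countable. For $t\notin u(E_\reg)$, the set $E\cap\{u=t\}$ is contained in $S$. By Eilenberg's inequality \cite[Theorem~7.7]{Mat} and Lemma~\ref{lem:ae},
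\[
\int^*\HH^{d-1}(S\cap\{u=t\})\,dt\le C\Lip(u)\,\HH^d(S)=0.
\]
This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
The last assertion follows from the first and Lemma~\ref{lem:merid}. So assume that $E$ is linked. By Lemmas~\ref{lem:ae} and~\ref{lem:merid}, there is $x\in E_\reg$ with $\mathfrak m_E(x)\ne0$. We claim that
\begin{equation}\label{eq:flatinf}
\liminf_{r\to\infty}\beta(x,r)=0.
\end{equation}

Let $\Delta$ be a small closed $k$-disk centered at $x$ and normal to $E_\reg$. Then $\Delta\cap E=\{x\}$, and $Z:=\partial\Delta$ represents $\pm\mathfrak m_E(x)$. By Lemma~\ref{lem:levels}, we can choose $t$ such that
\[
u(x)<t<\min_Zu\quad\text{and}\quad\HH^{d-1}(E\cap\{u=t\})=0.
\]
Consider the open sets
\[
O_-:=\R^n\setminus(E\cap\{u\le t\}),\qquad O_+:=\R^n\setminus(E\cap\{u\ge t\}).
\]
Their intersection is $\R^n\setminus E$, and their union is $\R^n\setminus(E\cap\{u=t\})$. By Lemma~\ref{lem:small}, $H_k(O_-\cup O_+)=0$. So the Mayer--Vietoris sequence shows that
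\[
\widetilde H_{k-1}(\R^n\setminus E)\longrightarrow\widetilde H_{k-1}(O_-)\oplus\widetilde H_{k-1}(O_+)
\]
is injective. The sphere $Z$ bounds $\Delta$ in $O_+$. If \eqref{eq:flatinf} were false, Theorem~\ref{thm:morse} would show that $Z$ also bounds in $\{u>t\}\subset O_-$. Then $\mathfrak m_E(x)=0$, a contradiction. This proves \eqref{eq:flatinf}.

Choose $r_j\to\infty$ with $\beta(x,r_j)\le\eps_*$. Apply Proposition~\ref{prop:reg}(i) with $\omega=0$, $\alpha=1/2$ and $r_0=r_j$. For every fixed $r>0$ we get
\[
\beta(x,r)\le C(r/r_j)^{1/2}\longrightarrow0.
\]
Hence $E$ is contained in a $d$-plane, and $\mu$ is flat by Lemma~\ref{lem:flat}(a).
\end{proof}

\section{Singular integrals on generalized H\"older spaces}\label{sec:sio}

The following result is proved by the classical method of freezing coefficients.

\begin{proposition}\label{prop:sio}
Let $\omega$ be as in Theorem~\ref{thm:main}, and let $\Sigma$ be a compact $\CC^{1,\omega}$-submanifold. For $Q$ as in Theorem~\ref{thm:main}(c) and $f\in\CC^\omega(\Sigma)$, the limit \eqref{eq:T} exists uniformly on $\Sigma$, and
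\[
\|Tf\|_{\CC^\omega(\Sigma)}\le C_{\Sigma,\omega}\|Q\|_{\CC^2(S^{n-1})}\|f\|_{\CC^\omega(\Sigma)}.
\]
\end{proposition}

\begin{proof}
Normalize the norms of $Q$ and $f$ to be $1$. Using a partition of unity, we may assume that $f$ is supported well inside a graph chart. Away from the support of $f$, the function $Tf$ is Lipschitz, and $t\le C\omega(t)$ for $t\le D$. So it suffices to estimate $Tf$ in the chart.

After a cutoff, the chart is $\Phi(z)=(z,\varphi(z))$ with $\nabla\varphi\in\CC^\omega(\R^d)$. Let $g$ be the product of $f\circ\Phi$ and the Jacobian of $\Phi$, extended by zero. Then $g\in\CC^\omega(\R^d)$, and $g$ has compact support. Set
\[
N(z,w):=Q\big(\Phi(z)-\Phi(w)\big)g(w),\qquad N_z(v):=Q\big(D\Phi(z)v\big)g(z).
\]
The vectors $\Phi(z)-\Phi(w)$ and $D\Phi(z)(z-w)$ differ by $O(\omega(|z-w|)|z-w|)$. Every point of the segment joining them has norm at least $|z-w|$. Hence
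\begin{equation}\label{eq:freeze}
|N(z,w)-N_z(z-w)|+|z-w|\,\big|\nabla_zN(z,w)-(\nabla N_z)(z-w)\big|\le C\,\frac{\omega(|z-w|)}{|z-w|^d}.
\end{equation}

Let $\chi$ be a smooth radial function which equals $1$ on $B(0,1)$ and is supported in $B(0,2)$. For $0<r\le D$, put $\chi_r:=\chi(\cdot/r)$. The odd function $N_z\chi_r$ has integral zero over $\{v:|D\Phi(z)v|>\eps\}$. This set differs from $\{v:|\Phi(z)-\Phi(z-v)|>\eps\}$ by a set of measure $O(\eps^d\omega(\eps))$, on which $|v|$ is comparable to $\eps$. Therefore \eqref{eq:T} converges uniformly, and $Tf\circ\Phi=I_r+J_r$, where
\begin{align*}
I_r(z)&:=\int\big[N(z,w)-N_z(z-w)\big]\chi_r(z-w)\,dw,\\
J_r(z)&:=\int N(z,w)\big(1-\chi_r(z-w)\big)\,dw.
\end{align*}
By \eqref{eq:freeze}, \eqref{eq:adm} and \eqref{eq:zyg}, we have $|I_r|\le C\int_0^{2r}\omega(s)\,ds/s\le C\omega(r)$.

The gradient of $v\mapsto N_z(v)(1-\chi_r(v))$ is integrable and has integral zero. Subtracting it from the integrand of $\nabla J_r(z)$ and using \eqref{eq:freeze} and \eqref{eq:tail}, we obtain
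\[
|\nabla J_r(z)|\le C\int_r^\infty\omega(s)\frac{ds}{s^2}\le C\,\frac{\omega(r)}r.
\]
Taking $r=|z-z'|$ gives $|Tf(\Phi(z))-Tf(\Phi(z'))|\le C\omega(|z-z'|)$. Taking $r=D$ shows that $Tf$ is bounded.
\end{proof}

\section{Proofs of Theorems~\ref{thm:vmo} and~\ref{thm:main}}\label{sec:main}

The rigidity theorem enters through the following uniform bound.

\begin{proposition}\label{prop:uniform}
Let $\mu$ have an admissible modulus $\omega$, and suppose that its support $\Sigma$ is compact and fully linked. Then there is $r_0>0$ such that $\beta(x,r)\le\eps_*$ for all $x\in\Sigma$ and $0<r\le r_0$.
\end{proposition}

\begin{proof}
Let $\Sigma_0:=\{x\in\Sigma_\reg:\mathfrak m_\Sigma(x)\ne0\}$. This set is relatively open in $\Sigma$. We first find an $r_0$ that works for all $x\in\Sigma_0$.

Suppose there is none. For $x\in\Sigma_0$, let $s(x):=\inf\{r:\beta(x,r)>\eps_*\}$, which is positive because $x\in\Sigma_\reg$. Then $s(x_j)\to0$ for some $x_j\in\Sigma_0$. Choose $r_j\in[s(x_j),2s(x_j))$ with $\beta(x_j,r_j)>\eps_*$. The rescalings $\mu_j:=\mu_{x_j,r_j}$ satisfy
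\[
\beta_{\mu_j}(0,1)>\eps_*,\qquad\beta_{\mu_j}(0,1/2)\le\eps_*.
\]
For large $j$, Proposition~\ref{prop:reg} applies to $\mu_j$ at the origin and at scale $1/2$. After rotations, the plane $P$ does not depend on $j$, and neither does the sphere $Z$ of Lemma~\ref{lem:sphere}. This sphere is at distance at least $\kappa/8$ from $\supp\mu_j$, and it does not bound in $\R^n\setminus\supp\mu_j$.

Pass to a subsequence with $\mu_j\to\nu$. By Lemma~\ref{lem:limit}, $\nu$ is reflectionless. The sphere $Z$ misses $\supp\nu$. If it bounded a chain in $\R^n\setminus\supp\nu$, the compact carrier of that chain would miss $\supp\mu_j$ for large $j$, which is impossible. So $\supp\nu$ is linked, and $\nu$ is flat by Theorem~\ref{thm:rigid}. By \eqref{eq:usc}, $\beta_{\mu_j}(0,1)\to0$, a contradiction.

Thus $r_0$ exists for $\Sigma_0$. We may assume that $r_0\le\diam\Sigma$ and $\omega(r_0)\le\eps_*$. By Lemma~\ref{lem:sphere}, $\Sigma\cap B(x,\kappa r_0/2)\subset\Sigma_0$ for every $x\in\Sigma_0$. Hence $\Sigma_0$ is also closed.

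Suppose that $\Sigma_1:=\Sigma\setminus\Sigma_0$ is nonempty. It is relatively open and closed, so it is linked. By Lemmas~\ref{lem:ae} and~\ref{lem:merid}, there is $x\in\Sigma_1\cap\Sigma_\reg$ with $\mathfrak m_{\Sigma_1}(x)\ne0$. A small sphere represents both $\mathfrak m_\Sigma(x)$ and $\mathfrak m_{\Sigma_1}(x)$. Since it does not bound in $\R^n\setminus\Sigma_1$, it does not bound in the smaller set $\R^n\setminus\Sigma$. Hence $x\in\Sigma_0$, a contradiction. Therefore $\Sigma_0=\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vmo}]
Let $G$ be the vector-valued function which represents $R\mu$.

For (i), let $G_{x,s}$ be the $\mu$-mean of $G$ on $B(x,s)$, and set
\[
\eta(r):=\sup_{x\in\Sigma,\ s\le r}\Big(s^{-d}\int_{B(x,s)}|G-G_{x,s}|^2\,d\mu\Big)^{1/2},\qquad\omega(r):=\sup_{s\ge r}\,(r/s)^{1/2}\eta(s).
\]
By the John--Nirenberg inequality, $\eta$ is bounded and $\eta(0^+)=0$. So $\omega$ is admissible with $M=1$ and $\alpha=1/2$. By the Cauchy--Schwarz inequality, $\mu$ has modulus $\omega$.

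Propositions~\ref{prop:uniform} and~\ref{prop:reg} now show that $\Sigma$ is a topological $d$-manifold, and that $\sup_{x\in\Sigma}\beta(x,r)\to0$ as $r\to0$. Let $x_j\in\Sigma$ and $r_j\to0$. Every subsequential limit of $\mu_{x_j,r_j}$ is reflectionless and supported in a $d$-plane, hence flat. By convergence of the supports, $b(x_j,r_j)\to0$. This proves (i).

For (ii), the function $\omega$ is admissible by Section~\ref{sec:gmt}. If $\phi$ is balanced and supported in $B(x,r)$, then
\[
|\langle R\mu,\phi\rangle|=\Big|\int\big(G-G(x)\big)\phi\,d\mu\Big|\le C\omega(r)\,r^{d/2}\|\phi\|_{L^2(\mu)}.
\]
So $\mu$ has modulus $C\omega$. By Proposition~\ref{prop:uniform}, Proposition~\ref{prop:reg}(iii) applies at every point of $\Sigma$. Since $t^\alpha\le C\omega(t)$ for $t\le D$, the resulting graphs are of class $\CC^{1,\omega}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
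\ \par\smallskip
\noindent\underline{\it Proof of $(a)\Rightarrow(c)$}. The set $\Sigma$ is fully linked by Example~\ref{ex:linked}. The remaining assertions are contained in Proposition~\ref{prop:sio}.

\smallskip
\noindent\underline{\it Proof of $(c)\Rightarrow(b)$}. Take $Q(z)=z_j/|z|^{d+1}$ and $f=1$, and integrate the truncated integrals in \eqref{eq:T} against a Lipschitz function $\phi$. By antisymmetry and dominated convergence, the result tends to $\langle R_j1,\phi\rangle$. By uniform convergence, it also tends to $\int(T1)\phi\,d\sigma$. Hence $R_j1=T1\in\CC^\omega(\Sigma)$.

\smallskip
\noindent\underline{\it Proof of $(b)\Rightarrow(a)$}. Apply Theorem~\ref{thm:vmo}(ii) with $\mu=\sigma$.
\end{proof}

\end{document}
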